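\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hs}{hs}

\begin{document}

\title{A MAUREY--PISIER THEOREM FOR SCHATTEN CLASSES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an infinite dimensional Banach space. We prove that the
comparison between the Gaussian sums $\sum g_{ij}x_{ij}$ and
$\sum g_ih_jx_{ij}$ in $X$ determines the smallest and the largest $r$ for
which the Schatten class $S_r$ is finitely representable in $X$. It follows
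that Pisier's property $(\alpha)$ fails at a polynomial rate exactly when
some $S_r$ with $r\ne2$ is finitely representable in $X$. The theorem also
accounts for the matrix examples which limit the factorization of absolutely
summing operators on $C^*$-algebras. We then estimate the size of the
subspaces obtained. In particular, for $1\le p<r<2$, the space $S_r^k$ embeds
almost isometrically into $S_p^n$ with $n$ proportional to $k$.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Maurey and Pisier \cite{MP}, the spaces $\ell_p^n$
are the only obstructions to type and cotype: if $p$ is the supremum of the
types of an infinite dimensional Banach space $X$, and $q$ is the infimum of
its cotypes, then $\ell_p$ and $\ell_q$ are finitely representable in $X$.
This paper gives the corresponding theorem for the Schatten classes.

The inequalities which these classes violate have been known for a long time.
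Gordon and Lewis \cite{GL} showed that the identity from the $n\times n$
matrices with the operator norm into the Hilbert--Schmidt matrices has
absolutely summing norm of order $n$, while its factorizations through $L_1$
have norm at least of order $n^{3/2}$. Randrianantoanina \cite{Ra} proved that
absolutely summing operators from a $C^*$-algebra into $\ell_2$ factor through
$S_4$, and used this example to show that the exponent $4$ is best possible.
Pisier \cite{P1} introduced property $(\alpha)$, which holds in subspaces of
Banach lattices of finite cotype and fails in $S_r$ for $r\neq2$. One
computation lies behind all these examples. A Gaussian matrix $[g_{ij}]$ and a
random rank one matrix $[g_ih_j]$ have comparable size when tested against any
linear functional, but their norms in $S_r$ differ by the factor
$n^{1/r-1/2}$.

Our main result says that this computation detects nothing except Schatten
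classes. If the two random matrices can be told apart at the rate
$n^{1/r-1/2}$, $r<2$, by linear maps into an arbitrary Banach space $X$, then
$X$ contains almost isometric copies of all the spaces $S_r^k$. The same is
true in the range $r>2$ for the extreme rate. We know of no earlier converse
of this kind. As consequences we characterize the polynomial failure of
property $(\alpha)$, and we determine the quotients of $C^*$-algebras on which
the examples of \cite{GL} and \cite{Ra} can be carried out.

The proof associates a unitarily invariant norm to every $X$-valued Gaussian
chaos of order two. A form of Krivine's theorem \cite{Kr} then places the
Schatten classes in $L_2(X)$. The main point is to pass from $L_2(X)$ to $X$.
We do this by showing that the norm of a chaos is concentrated whenever the
sums of its independent copies grow either faster or more slowly than they
would in a Hilbert space.

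In the last section we estimate the dimension of the subspaces, following the
method used by Pisier \cite{P2} for $\ell_r^k$. This yields the matrix version
of a theorem of Johnson and Schechtman \cite{JS}: for $1\le p<r<2$, the space
$S_r^k$ embeds almost isometrically into $S_p^{n}$ with $n\le Ck$. Embeddings
between non-commutative $L_p$-spaces in this range were first constructed by
Junge \cite{Ju}; what is new here is the proportional dimension, which is
optimal. The case $r=2$ is due to Figiel, Lindenstrauss and Milman
\cite{FLM}. For the difficulties in carrying commutative dimension estimates
over to matrices, see Naor, Pisier and Schechtman \cite{NPS}.

The books \cite{DJT}, \cite{MS} and \cite{TJ} contain the background on
summing operators and local theory, and \cite{BLM} the background on
concentration of measure.

\section{Preliminaries}

This section fixes the notation and lists the known results to be used. The
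scalars are real or complex. In the real case ``unitary'' means orthogonal.
We write $M_n$ for the $n\times n$ matrices, $s_1(z)\ge s_2(z)\ge\cdots$ for
the singular values of $z$, and $\|z\|_r$ for their $\ell_r$-norm. The space
$S_r^n$ is $M_n$ with this norm, and $1/r+1/r'=1$. A Gaussian vector or matrix
has independent standard real or complex Gaussian entries, with $\E|g|^2=1$.
The letters $C$ and $c$ denote positive absolute constants, and $\asymp$ means
equivalence up to such constants.

\begin{definition}
A Banach space $Y$ is crudely finitely representable in $X$ if there is a $D$
such that every finite dimensional subspace of $Y$ is $D$-isomorphic to a
subspace of $X$. It is finitely representable in $X$ if this holds for every
$D>1$.
\end{definition}

For $Y=S_r$ it is enough to embed the spaces $S_r^k$.

\begin{definition}
Let $\Phi:M_n\to X$ be linear. Let $G$ be an $n\times n$ Gaussian matrix and
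let $g,h$ be independent Gaussian column vectors. Set
$$\ell(\Phi)=\big(\E\|\Phi(G)\|^2\big)^{1/2},\qquad
\chi(\Phi)=\big(\E\|\Phi(gh^*)\|^2\big)^{1/2}.$$
We denote by $\alpha_n^+(X)$ and $\alpha_n^-(X)$ the least constants such
that, for every $\Phi:M_n\to X$,
$$\ell(\Phi)\le\alpha_n^+(X)\,\chi(\Phi)\qquad\text{and}\qquad
\chi(\Phi)\le\alpha_n^-(X)\,\ell(\Phi).$$
\end{definition}

The boundedness of these two sequences gives the one-sided forms of property
$(\alpha)$ considered by van Neerven and Weis \cite{NW}.

\begin{definition}
A norm $N$ on the finitely supported real sequences is symmetric if it is
invariant under permutations and changes of sign. We write $\one_m$ for the
sequence of $m$ ones, $N(1)$ for $N(\one_1)$, and $a\otimes d$ for the family
$(a_id_j)_{i,j}$.
\end{definition}

A symmetric norm increases with the moduli of the coordinates. We identify
sequences with diagonal matrices. Thus $x\otimes\one_m$ is the direct sum of
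$m$ copies of the matrix $x$.

We shall use the following facts.

\begin{itemize}
\item[(F1)] If $G$ is an $n\times m$ Gaussian matrix and $m\le n$, then
$\E\|G\|_\infty^2\le Cn$ and $\Prob(\|G\|_\infty>C_0\sqrt n)\le e^{-4n}$, with
$C_0$ absolute. If $m=n$, then $G=U|G|$, where $U$ is a Haar unitary
independent of $|G|$, and $\E|G|=\kappa_n\sqrt n\,I$ with $\kappa_n\ge c$
(see \cite{MaP}).

\item[(F2)] (Kahane) All moments of a seminorm of a Gaussian vector are
equivalent, with constants depending only on the exponents. Applying this
twice gives the same statement for $\|\Phi(gh^*)\|$.

\item[(F3)] (Efron--Stein, see \cite{BLM}) If $F$ is a function of independent
variables $\omega_1,\dots,\omega_m$, then
$\Var F\le\sum_l\E\Var_{\omega_l}F$. In particular
$\Var F\le\sum_l\E(F-F_l)^2$ whenever each $F_l$ does not depend on
$\omega_l$.

\item[(F4)] Let $\gamma$ be a Gaussian vector in $\R^D$. If $F$ is
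$\sigma$-Lipschitz, then $\Var F(\gamma)\le\sigma^2$. If $F$ is locally
Lipschitz and $F(\gamma)$ is integrable, then for $\theta\in\R$
(\cite{P3}, Theorem 2.2)
$$\E e^{\theta(F(\gamma)-\E F(\gamma))}\le
\E\exp\big(\pi^2\theta^2|\nabla F(\gamma)|^2/8\big).$$

\item[(F5)] (Talagrand \cite{Ta}) Let $W\subset\R^D$ be compact. Let
$(Y_w)_{w\in W}$ be a continuous process such that
$\E\exp\big(|Y_w-Y_{w'}|^2/4|w-w'|^2\big)\le2$ for $w\ne w'$. Then
$$\E\sup_{w,w'\in W}|Y_w-Y_{w'}|\le C\,\E\sup_{w\in W}\langle w,\gamma\rangle .$$

\item[(F6)] The unit ball and the unit sphere of a normed space of real
dimension $D$ contain $\eta$-nets with at most $(1+2/\eta)^D$ points. If
$\eta\le1/3$ and a linear map $T$ satisfies $\big|\|Tx\|-1\big|\le\eta$ on an
$\eta$-net of the sphere, then $\big|\|Tx\|-1\big|\le3\eta$ on the whole
sphere (see \cite{MS}).
\end{itemize}

\section{Main Theorem}

\begin{theorem}\label{main}
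Let $X$ be an infinite dimensional Banach space. There exist
$1\le p\le2\le q\le\infty$ such that, as $n\to\infty$,
$$\alpha_n^+(X)=n^{\frac1p-\frac12+o(1)}\qquad\text{and}\qquad
\alpha_n^-(X)=n^{\frac12-\frac1q+o(1)}.$$
These exponents have the following properties:
\begin{itemize}
\item[(1)] $S_r$ is finitely representable in $X$ for every
$r\in[p,2]\cup\{q\}$;
\item[(2)] if $S_r$ is crudely finitely representable in $X$, then
$p\le r\le q$ and $S_r$ is finitely representable in $X$.
\end{itemize}
\end{theorem}

The proof uses a family of auxiliary norms. Let $\Phi:M_n\to X$ be linear and
non-zero. For a square matrix $x$ of any size $m$, put
$$N_\Phi(x)=\big(\E\|\Phi(GxH^*)\|^2\big)^{1/2},$$
where $G$ and $H$ are independent $n\times m$ Gaussian matrices. Since the laws
of $G$ and $H$ are unitarily invariant, $N_\Phi(x)$ depends only on the
singular values of $x$, and it is a symmetric norm of them. We record three
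properties.

First, the family is stable under tensor products. Let $d\in\R^j$ be non-zero.
Define $\Psi$ on $M_{nj}$, viewed as the $j\times j$ matrices of $n\times n$
blocks, by $\Psi([y_{st}])=\Phi(\sum_sd_sy_{ss})$. Then
\begin{equation}\label{tens}
N_\Psi(x)=N_\Phi(x\otimes d)\quad\text{for every }x.
\end{equation}

Second,
\begin{equation}\label{ends}
N_\Phi(1)=\chi(\Phi)\qquad\text{and}\qquad
N_\Phi(\one_n)\asymp\sqrt n\,\ell(\Phi).
\end{equation}
Indeed, for $m=n$ the matrix $GH^*$ has the law of $G|H|$. Jensen's inequality
and (F1) give the lower estimate. The upper one follows from (F1), because
$|H|/\|H\|_\infty$ is a convex combination of unitaries.

Third, suppose that $\|z\|_r\le\|\Phi z\|\le D\|z\|_r$ for all $z\in M_n$. Then
\begin{equation}\label{model}
c\,n\,m^{1/r}\le N_\Phi(\one_m)\le CD\,n\,m^{1/r}\qquad(1\le m\le n).
\end{equation}
Indeed, $GH^*$ has rank at most $m$, so (F1) gives
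$(\E\|GH^*\|_r^2)^{1/2}\le Cnm^{1/r}$ for every $r$. The reverse estimate
follows from this one for $r'$ and from
$n^2m=\E\|GH^*\|_2^2\le\E\big(\|GH^*\|_r\|GH^*\|_{r'}\big)$.

We begin with the case where the norms $N_\Phi$ are already close to an
$\ell_r$-norm.

\begin{proposition}\label{descent}
Let $1\le r\le\infty$, $r\ne2$. Suppose that for every $k$ and every
$\delta>0$ there are $n$ and $\Phi:M_n\to X$ such that
\begin{equation}\label{close}
(1-\delta)\|a\|_r\le N_\Phi(a)\le(1+\delta)\|a\|_r\qquad(a\in\R^k).
\end{equation}
Then $S_r$ is finitely representable in $X$.
\end{proposition}

\begin{proof}
We need two estimates of variance, one for each side of $r=2$.

\begin{lemma}\label{var}
Let $Z_1,\dots,Z_m$ be independent copies of $Z=\Phi(GxH^*)$. Then
\begin{itemize}
\item[(a)] $\Var\|Z_1+\dots+Z_m\|\le m\,N_\Phi(x)^2$;
\item[(b)] $m\Var\|Z\|\le C\,N_\Phi(x\otimes\one_m)^2$.
\end{itemize}
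\end{lemma}

Part (a) follows from (F3), with $F_l$ the norm of the sum from which $Z_l$ is
omitted.

For (b), regard the matrices as a real Euclidean space with the
Hilbert--Schmidt norm $|\cdot|$. For $\xi$ in the unit ball of $X^*$ define
$w_\xi(H)$ by
$$\operatorname{Re}\xi\big(\Phi(GxH^*)\big)=\langle G,w_\xi(H)\rangle
\quad\text{for all }G,$$
and put $\sigma(H)=\sup_\xi|w_\xi(H)|$. Each $w_\xi$ is real-linear, so
$\sigma$ is a seminorm. For fixed $H$, the function $G\mapsto\|Z\|$ is
$\sigma(H)$-Lipschitz. Hence $\Var_G\|Z\|\le\sigma(H)^2$ by (F4). By (F3), and
since $G$ and $H$ play the same role, it suffices to prove that
\begin{equation}\label{weakvar}
m\,\E\sigma(H)^2\le C\,N_\Phi(x\otimes\one_m)^2.
\end{equation}

Write $Z_l=\Phi(G_lxH_l^*)$ and fix $H_1,\dots,H_m$ for the moment. Let $W$ be
the compact set of all $m$-tuples $(w_\xi(H_l))_{l\le m}$. It contains $0$.
Let $\gamma$ be an independent Gaussian vector in $\R^m$, and for
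$w=(w_l)\in W$ put $Y_w=|\sum_l\gamma_lw_l|$. Then
$$|Y_w-Y_{w'}|\le\Big|\sum_l\gamma_l(w_l-w_l')\Big|.$$
The right-hand side is the length of a centered Gaussian vector $S$ with
$\E|S|^2=|w-w'|^2$. Diagonalizing its covariance gives
$\E\exp(|S|^2/4\E|S|^2)\le e^{1/2}$. So (F5) applies, and it gives
$$\E_\gamma\,\sigma\Big(\sum_l\gamma_lH_l\Big)=\E_\gamma\sup_{w\in W}Y_w
\le C\,\E_G\sup_{w\in W}\sum_l\langle G_l,w_l\rangle
=C\,\E_G\Big\|\sum_lZ_l\Big\|.$$
By (F2), the left-hand side may be replaced by the corresponding second
moment. Square this inequality and integrate over the $H_l$:
$$\E\,\sigma\Big(\sum_l\gamma_lH_l\Big)^2\le C\,\E\Big\|\sum_lZ_l\Big\|^2
=C\,N_\Phi(x\otimes\one_m)^2 .$$
For fixed $\gamma$, the matrix $\sum_l\gamma_lH_l$ has the law of $|\gamma|H$.
The left-hand side is therefore $m\,\E\sigma(H)^2$. This proves
(\ref{weakvar}) and the lemma. (For related uses of chaining in the study of
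vector valued chaos, see \cite{ALM}.)

We return to the proposition. Fix $k$ and $0<\eta\le1/3$, and choose a finite
$\eta$-net in the unit sphere of $S_r^k$. Given $m$ and $0<\delta<1$, take
$\Phi$ satisfying (\ref{close}) on $\R^{km}$. Define a random linear map
$T:M_k\to X$ by
$$Tx=m^{-1/r}\sum_{l=1}^m\Phi(G_lxH_l^*)\ \text{ if }r<2,\qquad
Tx=\Phi(GxH^*)\ \text{ if }r>2.$$
Let $\|x\|_r=1$, so that $\|x\otimes\one_m\|_r=m^{1/r}$. In both cases
$(\E\|Tx\|^2)^{1/2}$ lies between $1-\delta$ and $1+\delta$. By part (a) of the
lemma if $r<2$, and by part (b) if $r>2$,
$$\Var\|Tx\|\le C\,m^{-|1-2/r|}.$$
If $m$ is large and $\delta$ is small, Chebyshev's inequality shows that, with
positive probability, $\big|\|Tx\|-1\big|\le\eta$ at every point of the net.
Now (F6) finishes the proof.
\end{proof}

The next proposition supplies the hypothesis (\ref{close}). It is a
quantitative form of Krivine's theorem for symmetric norms (compare \cite{Kr},
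\cite{Ro} and \cite{LT}, Theorem 2.b.6), and we include a direct proof.

\begin{proposition}\label{kriv}
Let $1\le r<\infty$, $k\ge1$ and $\delta>0$. There are $\eps>0$ and $L_0$ with
the following property. Let $N$ be a symmetric norm such that, for some
integer $L\ge L_0$,
\begin{equation}\label{three}
N(1)=1,\qquad N(\one_L)\ge L^{\frac1r-\eps},\qquad
N(\one_{L^2})\le L^{\frac2r+\eps}.
\end{equation}
Then there is a finite non-zero sequence $d$ such that
$$(1-\delta)\|a\|_rN(d)\le N(a\otimes d)\le(1+\delta)\|a\|_rN(d)
\qquad(a\in\R^k).$$
\end{proposition}

\begin{proof}
Let $0<\eta\le1/2$. Choose $0<\eps<1/(3r)$ so small that the exponents
$r_\pm=(1/r\mp3\eps)^{-1}$ satisfy $|\sum_i|a_i|^{r_\pm}-1|\le\eta$ on the unit
sphere of $\ell_r^k$. Put $R=L^2$ and
$$f(s)=s^{-1/r}\min(s/L,L/s)^{3\eps}\quad(s>0),\qquad d=(f(1),\dots,f(R)).$$
The function $f$ is a decreasing bijection of $(0,\infty)$, and
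$f(us)\le u^{-2}f(s)$ for $0<u\le1$. Its inverse $\varphi$ satisfies
$u^{r_+}\varphi(t)\le\varphi(t/u)\le u^{r_-}\varphi(t)$ for $0<u\le1$.

We may assume that $a_i\ge0$ and $\|a\|_r=1$. Omitting the indices with
$a_i=0$, we have
$$(1-\eta)\varphi(t)\le\sum_i\varphi(t/a_i)\le(1+\eta)\varphi(t)\qquad(t>0).$$
Let $y$ be the decreasing rearrangement of $a\otimes d$. The number of indices
$j$ with $y_j\ge t$ is
$$n(t)=\sum_i\min\big(R,\lfloor\varphi(t/a_i)\rfloor\big).$$

If $y_j>0$, then $j\le n(y_j)\le(1+\eta)\varphi(y_j)$, and hence
$y_j\le(1+\eta)^2f(j)$. Since $y$ has at most $kR$ non-zero terms,
$$N(y)\le(1+\eta)^2\big(N(d)+kf(R)N(\one_R)\big).$$

If $j+k\le R/2$, take $t=f((j+k)/(1-\eta))$. Then
$\varphi(t/a_i)\le\varphi(t)\le R$, so $n(t)\ge(1-\eta)\varphi(t)-k=j$. Hence
$y_j\ge t\ge(1-\eta)^2f(j+k)$. Since $f(R/2)\le4f(R)$, we get
$$N(y)\ge(1-\eta)^2\big(N(d)-kf(1)-4f(R)N(\one_R)\big).$$

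Finally $f(1)=L^{-3\eps}$, and (\ref{three}) gives
$$N(d)\ge f(L)N(\one_L)\ge L^{-\eps},\qquad f(R)N(\one_R)\le L^{-2\eps}.$$
The error terms in the two estimates of $N(y)$ are therefore at most
$(k+4)L^{-\eps}N(d)$. It remains to take $\eta$ small and then $L_0$ large.
\end{proof}

\noindent
{\bf Proof of Theorem~\ref{main}.}
Propositions \ref{descent} and \ref{kriv}, together with (\ref{tens}), give
the following criterion. \emph{Let $1\le r<\infty$, $r\neq2$. Suppose that for
every $\eps>0$ and all large $L$, some norm $N_\Phi$ satisfies
(\ref{three}). Then $S_r$ is finitely representable in $X$.}

Define
$$\beta_m^+=\sup_\Phi\frac{N_\Phi(\one_m)}{N_\Phi(1)},\qquad
\beta_m^-=\inf_\Phi\frac{N_\Phi(\one_m)}{N_\Phi(1)},$$
where $\Phi$ ranges over the non-zero linear maps from all the spaces $M_n$
into $X$. Both sequences are non-decreasing. Maps of rank one give the ratio
$\sqrt m$, so $1\le\beta_m^-\le\sqrt m\le\beta_m^+\le m$. By (\ref{tens}),
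\begin{equation}\label{sub}
\beta_m^-N_\Phi(\one_l)\le N_\Phi(\one_{ml})\le\beta_m^+N_\Phi(\one_l).
\end{equation}
Thus $\beta^+$ is submultiplicative and $\beta^-$ is supermultiplicative. By
Fekete's lemma there are $1\le p\le2\le q\le\infty$ such that
$$m^{1/p}\le\beta_m^+\le m^{1/p+o(1)},\qquad
m^{1/q-o(1)}\le\beta_m^-\le m^{1/q}.$$
We show that these $p$ and $q$ have the required properties.

We start with (1). The case $r=2$ is Dvoretzky's theorem.

Suppose that $p<2$, and let $\eps>0$. Choose $\Phi$ with $N_\Phi(1)=1$ and
$N_\Phi(\one_{L^2})\ge\frac12L^{2/p}$. For large $L$ we have
$N_\Phi(\one_{L^2})\le\beta^+_{L^2}\le L^{2/p+\eps}$ and, by (\ref{sub}),
$$N_\Phi(\one_L)\ge\frac{L^{2/p}}{2\beta_L^+}\ge L^{1/p-\eps}.$$
The criterion shows that $S_p$ is finitely representable in $X$. The same is
then true of $S_r$ for $p<r<2$, by Theorem~\ref{js} below, whose proof is
independent of this section.

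Suppose that $2<q<\infty$. Choose $\Phi$ with $N_\Phi(1)=1$ and
$N_\Phi(\one_{L^2})\le2L^{2/q}$. For large $L$ this is at most $L^{2/q+\eps}$,
and $N_\Phi(\one_L)\ge\beta_L^-\ge L^{1/q-\eps}$. The criterion applies with
$r=q$.

If $q=\infty$, then $\beta_k^-=1$ for every $k$. So there is a $\Phi$ with
$N_\Phi(1)=1$ and $N_\Phi(\one_k)\le1+\delta$. This is (\ref{close}) for
$r=\infty$, and Proposition~\ref{descent} applies directly.

For (2), suppose that every $S_r^n$ is $D$-isomorphic to a subspace of $X$. By
(\ref{model}), for each $n$ there is a $\Phi:M_n\to X$ with $N_\Phi(1)=1$ and
\begin{equation}\label{crude}
(CD)^{-1}m^{1/r}\le N_\Phi(\one_m)\le CD\,m^{1/r}\qquad(m\le n).
\end{equation}
Hence $p\le r\le q$. If $r\ne2,\infty$, then (\ref{crude}) with $n=L^2$ gives
(\ref{three}) for large $L$, so $S_r$ is finitely representable in $X$. The
cases $r=2$ and $r=\infty$ are contained in (1).

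It remains to identify the exponents. By (\ref{ends}),
$$\alpha_n^+(X)\le C\beta_n^+/\sqrt n\qquad\text{and}\qquad
\alpha_n^-(X)\le C\sqrt n/\beta_n^-,$$
which are the upper estimates. By (1), we may use (\ref{crude}) with $D=2$ and
$m=n$, for $r=p$ and for $r=q$. With (\ref{ends}) this gives
\begin{equation}\label{lower}
\alpha_n^+(X)\ge c\,n^{\frac1p-\frac12}\qquad\text{and}\qquad
\alpha_n^-(X)\ge c\,n^{\frac12-\frac1q}.
\end{equation}
The theorem is proved. \qed

\medskip

In the three corollaries below, $X$ is infinite dimensional. Let
$\alpha_n(X)$ be the least constant such that
$$\Big\|\sum_{i,j\le n}\theta_{ij}\eps_i\eps_j'x_{ij}\Big\|_{L_2(X)}\le
\alpha_n(X)\Big\|\sum_{i,j\le n}\eps_i\eps_j'x_{ij}\Big\|_{L_2(X)}$$
for all $x_{ij}\in X$ and all signs $\theta_{ij}$, where the $\eps_i$ and
$\eps_j'$ are independent random signs. Property $(\alpha)$ means that
$\sup_n\alpha_n(X)<\infty$.

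\begin{corollary}\label{alpha}
Exactly one of the following holds:
\begin{itemize}
\item[(i)] $\alpha_n(X)=n^{o(1)}$;
\item[(ii)] $S_r$ is finitely representable in $X$ for some $r\ne2$.
\end{itemize}
Moreover, either $S_1$ is finitely representable in $X$, or
$\alpha_n^+(X)=O(n^{1/2-\eps})$ for some $\eps>0$.
\end{corollary}

\begin{proof}
Gaussian and Rademacher averages of $m$ vectors differ by a factor at most
$C\sqrt{\log2m}$. Up to factors $n^{o(1)}$ we may therefore use signs in the
definitions of $\ell$ and $\chi$. The quantity $\ell(\Phi)$ is unchanged when
the vectors $\Phi(e_{ij})$ are multiplied by signs. Hence
$\alpha_n\le n^{o(1)}\alpha_n^+\alpha_n^-$. Conversely, the inequality defining
$\alpha_n$ can be applied in both directions, since $\theta_{ij}^2=1$.
Averaging it over random $\theta_{ij}$ gives
$\alpha_n^\pm\le n^{o(1)}\alpha_n$. So (i) means that $p=q=2$, and by
Theorem~\ref{main} this is the negation of (ii). The last assertion is the
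alternative $p=1$ or $p>1$.
\end{proof}

The next statement has no commutative counterpart: for $1\le r<2$, the space
$\ell_r$ embeds into $L_r(\ell_2)$ but not into $\ell_2$.

\begin{corollary}
Let $1\le r<2$ and $1\le s<\infty$. If $S_r$ is crudely finitely representable
in $L_s(X)$, then it is finitely representable in $X$.
\end{corollary}

\begin{proof}
By (F2) and Fubini's theorem, $\alpha_n^+(L_s(X))\le C_s\alpha_n^+(X)$. So $X$
and $L_s(X)$ have the same exponent $p$.
\end{proof}

We now come back to absolutely summing operators. Let $T:X\to S_2^n$ be an
operator, with adjoint $T^*:M_n\to X^*$. By (F2),
$\|Tx\|_2\le C\,\E|\langle T^*(gh^*),x\rangle|$ for every $x$, and therefore
\begin{equation}\label{summing}
\pi_1(T)\le C\chi(T^*).
\end{equation}
This is the estimate that makes the examples of \cite{GL} and \cite{Ra}
absolutely summing. Let $\hs(T)$ be the infimum of $\|J\|\,\|K\|_2$ over all
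factorizations $T=KJ$ through a Hilbert space. Recall that the dual of a
$C^*$-algebra has cotype $2$ (see \cite{TJ}), so the next corollary applies to
every infinite dimensional Banach space quotient of a $C^*$-algebra.

\begin{corollary}\label{sum}
Suppose that $X^*$ has cotype $2$. Let $0<a\le1/2$ and $1/t=1/2-a$. The
following are equivalent:
\begin{itemize}
\item[(i)] there are operators $T_n:X\to S_2^n$ with $\chi(T_n^*)\le1$ and
$\hs(T_n)\ge n^{a-o(1)}$;
\item[(ii)] for all $k$ and $\eps>0$, some quotient of $X$ is
$(1+\eps)$-isomorphic to $S_t^k$.
\end{itemize}
If they hold and $2\le s<2/(1-a)$, then some absolutely summing operator from
$X$ into $\ell_2$ does not factor through an operator of the class $S_s$.
\end{corollary}

\begin{proof}
If $T=KJ$, then $\ell(T^*)\le\|J\|\,\|K\|_2$. On the other hand, Pietsch's
factorization gives $\hs(T)\le\pi_2(T^*)$, and cotype $2$ gives
$\pi_2(T^*)\le C_X\ell(T^*)$. Every linear map $M_n\to X^*$ is an adjoint. So
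(i) says that $\alpha_n^+(X^*)\ge n^{a-o(1)}$. By Theorem~\ref{main}, this
holds exactly when $S_{t'}$ is finitely representable in $X^*$. Finite
dimensional subspaces of $X^*$ are the duals of finite dimensional quotients
of $X$, so this is (ii).

For the last assertion put $T=\bigoplus_j j^{-2}T_{2^j}$, which is absolutely
summing by (\ref{summing}). Suppose that $T=KJ$ with $K\in S_s$. Since $S_2^n$
has dimension $n^2$, H\"older's inequality gives
$\hs(T_n)\le j^2n^{1-2/s}\|K\|_s\|J\|$ for $n=2^j$. This contradicts (i),
because $1-2/s<a$.
\end{proof}

For $a=1/2$ we have $2/(1-a)=4$. Thus the argument of \cite{Ra} for the
optimality of $S_4$ can be carried out on a quotient of a $C^*$-algebra if and
only if that space has all the matrix algebras as almost isometric quotients.
The corollary concerns the operators controlled by (\ref{summing}); we make no
converse claim for arbitrary absolutely summing operators.

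\begin{remark}
The terms $o(1)$ in Theorem~\ref{main} and Corollary~\ref{alpha} cannot be
removed. Let $r_j\uparrow2$ and $n_j^{1/r_j-1/2}\to\infty$, and let $X$ be the
$\ell_2$-sum of the spaces $S_{r_j}^{n_j}$. Then $X$ has cotype $2$ and every
type less than $2$, so $p=q=2$. But $\alpha_n^+(X)$ is unbounded, by
(\ref{ends}) and (\ref{model}).
\end{remark}

\section{Dimension of the embeddings}

In this section we ask how large a space $S_r^k$, $1<r<2$, can be found in a
given Banach space. For the Schatten classes themselves the answer is the best
one allowed by the dimensions.

\begin{theorem}\label{js}
Let $1\le p<r<2$ and $\eps>0$. There is a constant $C(p,r,\eps)$ such that
$S_r^k$ is $(1+\eps)$-isomorphic to a subspace of $S_p^n$ whenever
$n\ge C(p,r,\eps)\,k$.
\end{theorem}

This will be deduced from the following general estimate and its proof. It is
the analogue of Pisier's theorem \cite{P2}, with a Haar unitary $U\in M_n$ in
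place of a random choice of signs.

\begin{theorem}\label{dim}
Let $1<r<2$ and $\eps>0$. There is $\delta=\delta(r,\eps)>0$ with the following
property. Let $\Phi:S_1^n\to X$ have norm at most $1$, and let
$\lambda=\E\|\Phi(U)\|$. Then $X$ contains a subspace $(1+\eps)$-isomorphic to
$S_r^k$ for every $k\le\delta\,(\lambda n^{-1/r})^{r'}$.
\end{theorem}

Both embeddings are given by one random map. Let $G_l,H_l$ $(l\ge1)$ be
independent $n\times n$ Gaussian matrices, and define $Z:M_n\to M_n$ by
$$Z(x)=\frac1n\sum_{l\ge1}l^{-1/r}G_l\,x\,H_l^* .$$
The series converges almost surely and in $L_2$, because $r<2$. Let $\Omega_0$
be the event that $\|G_l\|_\infty,\|H_l\|_\infty\le C_0\sqrt n$ for all
$l\le n$. By (F1), $\Prob(\Omega_0)\ge3/4$.

\begin{proposition}\label{dev}
Let $\|\cdot\|_*$ be a seminorm on $M_n$ with $\|\cdot\|_*\le\|\cdot\|_1$, and
put $\Lambda=\E\|Z(e_{11})\|_*$. Then
\begin{equation}\label{Lam}
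\Lambda\ge c\,n^{-1/r}\,\E\|U\|_* .
\end{equation}
Moreover, there is a constant $B_r$, depending only on $r$, such that
$$\Prob\Big(\Omega_0\cap\Big\{\big|\|Z(x)\|_*-\Lambda\big|>
(B_r+3B)k^{1/r'}\Big\}\Big)\le2e^{-Bnk}$$
for all $B>0$, all $1\le k\le n$, and all $x$ of rank at most $k$ with
$\|x\|_r=1$.
\end{proposition}

\begin{proof}
Let $u_j,v_j$ be independent Gaussian vectors divided by $\sqrt n$. For
$y\in\ell_2$ put $\nu(y)=\E\|\sum_jy_ju_jv_j^*\|_*$. This is a continuous
symmetric seminorm on $\ell_2$. It satisfies $\nu(y)\le\|y\|_1$, and
$\Lambda=\nu\big((j^{-1/r})_{j}\big)$. Hence
$$\Lambda\ge n^{-1/r}\nu(\one_n)=n^{-1/r}\,\E\|G_1H_1^*/n\|_* .$$
Taking the polar decompositions of $G_1$ and $H_1$, and using (F1) and Jensen's
inequality, we obtain (\ref{Lam}).

Write $x=\sum_{i\le k}a_i\xi_i\eta_i^*$, with $a_i\ge0$ and orthonormal systems
$(\xi_i)$, $(\eta_i)$. The vectors $G_l\xi_i$ and $H_l\eta_i$ are independent
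Gaussian vectors. Arrange the non-zero numbers $a_il^{-1/r}$ in a decreasing
sequence $(y_j)$. After relabelling, we have $Z(x)=\sum_jy_ju_jv_j^*$. The
number of terms with $y_j\ge t$ is $\sum_i\lfloor(a_i/t)^r\rfloor$, which lies
between $t^{-r}-k$ and $t^{-r}$. Thus
$$(j+k)^{-1/r}\le y_j\le j^{-1/r}.$$

Split $Z(x)=Z'+Z''$, where $Z'$ is the sum of the first $k$ terms. These terms
involve only indices $l\le k$. Since $\sum_{j\le k}j^{-1/r}\le r'k^{1/r'}$, we
have
\begin{equation}\label{head}
\|Z'\|_*\le C_0^2\,r'k^{1/r'}\quad\text{on }\Omega_0 .
\end{equation}
Put $F=\|Z''\|_*$. Since $(j+2k)^{-1/r}\le y_{j+k}\le j^{-1/r}$, the properties
of $\nu$ give
\begin{equation}\label{mean}
\Lambda-2r'k^{1/r'}\le\E F\le\Lambda .
\end{equation}

It remains to estimate the deviations of $F$. In the next computation we may
assume that the sum $Z''$ is finite, and then pass to the limit. Because
$\|uv^*\|_*\le|u|\,|v|$, the gradient of $F$ in the variables $u_j,v_j$
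satisfies
$$|\nabla F|^2\le\sum_{j>k}y_j^2\big(|u_j|^2+|v_j|^2\big).$$
Take $\theta=\pm nk^{1/r}/3$ and put $b_j=\pi^2\theta^2y_j^2/(8n)$. For $j>k$
we have $b_j\le n/4$, and in this range $\E\exp(b_j|u_j|^2)\le e^{2b_j}$. The
real coordinates of $u_j$ and $v_j$ have variance at most $1/n$, so (F4) gives
$$\E e^{\theta(F-\E F)}\le\exp\Big(4\sum_{j>k}b_j\Big)
\le\exp\Big(\frac r{2-r}\,nk\Big).$$
Here we used $\sum_{j>k}j^{-2/r}\le\frac r{2-r}k^{1-2/r}$. By Markov's
inequality,
$$\Prob\Big(|F-\E F|>3\Big(B+\frac r{2-r}\Big)k^{1/r'}\Big)\le2e^{-Bnk}.$$
Together with (\ref{head}) and (\ref{mean}), this proves the proposition with
$B_r=(C_0^2+2)r'+3r/(2-r)$.
\end{proof}

\noindent
{\bf Proof of Theorem~\ref{dim}.}
Put $\|z\|_*=\|\Phi z\|$ and fix $0<\eta<1/3$. We shall take $\delta\le1$.
Since $\lambda\le n$, this gives $k\le n$, and we regard $M_k$ as a corner of
$M_n$. The unit sphere of $S_r^k$ has an $\eta$-net with at most
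$(3/\eta)^{2k^2}$ points. Apply Proposition~\ref{dev} to each of them, with
$B=2\log(3/\eta)+3$. The exceptional subsets of $\Omega_0$ have total
probability at most $2e^{-3}<1/8$. By (\ref{Lam}), we have
$(B_r+3B)k^{1/r'}\le\eta\Lambda$ as soon as $\delta$ is small enough in terms
of $r$ and $\eta$. By (F6), with probability at least $5/8$,
\begin{equation}\label{iso}
\big|\|Z(x)\|_*-\Lambda\big|\le3\eta\Lambda\qquad(x\in M_k,\ \|x\|_r=1).
\end{equation}
For small $\eta$, the map $\Phi\circ Z$ is the required embedding. \qed

\medskip

Taking for $\Phi$ the identity of $S_1^n$, so that $\lambda=n$, we obtain
Theorem~\ref{js} for $p=1$. For $p>1$ we also need to control the largest
singular values of $Z(x)$.

\begin{lemma}\label{weak}
There is a constant $D$, depending only on $r$, such that with probability at
least $5/8$,
$$s_t(Z(x))\le D\,t^{-1/r}\|x\|_r\qquad(x\in M_n,\ 1\le t\le n).$$
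\end{lemma}

\begin{proof}
Let $\|z\|_{(j)}=s_1(z)+\dots+s_j(z)$. This norm is dominated by $\|z\|_1$ and
by $\sqrt j\,\|z\|_2$. So the corresponding number $\Lambda$ satisfies
$$\Lambda\le\sum_{l\le j}l^{-1/r}+\sqrt j\Big(\sum_{l>j}l^{-2/r}\Big)^{1/2}
\le C_r\,j^{1/r'}.$$
Every $x$ of rank at most $j$ with $\|x\|_r\le1$ can be written as
$V\operatorname{diag}(a)W^*$, where $V$ and $W$ are $n\times j$ contractions
and $a$ is in the unit ball of real $\ell_r^j$. Choose $\frac12$-nets in these
three balls. They give at most $5^{5nj}$ products, each of rank at most $j$ and
of $S_r$-norm at most $1$. By trilinearity, the supremum of $\|Z(x)\|_{(j)}$
over all such $x$ is at most $8$ times its maximum over these products.

The adjoint map $Z^*(b)=\frac1n\sum_ll^{-1/r}G_l^*\,b\,H_l$ has the same form
as $Z$, with the same event $\Omega_0$. Apply Proposition~\ref{dev}, with
$k=j$ and $B=12$, to $Z$ and to $Z^*$, for all $j\le n$ and all the non-zero
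products above, normalized in $S_r$. The exceptional subsets of $\Omega_0$
have total probability at most $\sum_j4\cdot5^{5nj}e^{-12nj}<1/8$. Hence, with
probability at least $5/8$,
$$\|Z(x)\|_{(j)},\ \|Z^*(x)\|_{(j)}\le D_1\,j^{1/r'}\|x\|_r$$
for all $j\le n$ and all $x$ of rank at most $j$. Here $D_1$ depends only on
$r$.

Now let $\|x\|_r\le1$, and let $b$ be a contraction of rank at most $t$. Split
the singular value decomposition of $x$ as $x=x_0+\sum_jx_j$. The part $x_0$
carries the first $t$ singular values. The index $j$ runs through the numbers
$2^it<n$ with $i\ge0$, and $x_j$ carries the singular values with indices in
$(j,2j]$. Then $|\tr(b^*Z(x_0))|\le D_1t^{1/r'}$. Also, $x_j$ has rank at most
$j$ and $\|x_j\|_\infty\le j^{-1/r}$, so
$$|\tr(b^*Z(x_j))|\le j^{-1/r}\|Z^*(b)\|_{(j)}\le D_1\,j^{1/r'-1/r}\,t^{1/r}.$$
Since $1/r'<1/r$, these bounds form a convergent geometric series. Summing
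them, and taking the supremum over $b$, we get
$t\,s_t(Z(x))\le\|Z(x)\|_{(t)}\le Dt^{1/r'}$.
\end{proof}

\noindent
{\bf Proof of Theorem~\ref{js}.}
We may assume that $p>1$. Fix $0<\eta<1/3$, and let $0<\tau<1$ be chosen
later. Suppose that $n\ge1/\tau$ and put $t=\lceil\tau n\rceil$, so that
$t\le\min(n,2\tau n)$. Define
$$\|z\|_{p,t}=\sup\big\{|\tr(b^*z)|:\ \|b\|_{p'}\le1,\
\|b\|_\infty\le t^{-1/p'}\big\}.$$
Then $\|z\|_{p,t}\le\|z\|_p$ and $t^{1/p'}\|z\|_{p,t}\le\|z\|_1$. Moreover
$\|U\|_{p,t}=n^{1/p}$ for every unitary $U$.

Apply the proof of Theorem~\ref{dim} to the norm
$\|z\|_*=t^{1/p'}\|z\|_{p,t}$, for which $\lambda\ge\tau^{1/p'}n$. Put
$\Lambda'=t^{-1/p'}\Lambda$. By (\ref{Lam}), $\Lambda'\ge c\,n^{1/p-1/r}$. By
(\ref{iso}), if $k\le\delta\tau^{r'/p'}n$, then with probability at least
$5/8$,
\begin{equation}\label{trunc}
\big|\|Z(x)\|_{p,t}-\Lambda'\big|\le3\eta\Lambda'
\qquad(x\in M_k,\ \|x\|_r=1).
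\end{equation}
Since $5/8+5/8>1$, we can fix a realization of $Z$ for which both
(\ref{trunc}) and the conclusion of Lemma~\ref{weak} hold.

Let $x\in M_k$ with $\|x\|_r=1$, and put $z=Z(x)$. Write $z=z'+z''$, where $z'$
carries the first $t$ singular values. Since $p<r$, Lemma~\ref{weak} gives
$\|z'\|_p\le D't^{1/p-1/r}$, with $D'$ depending only on $p$ and $r$. If
$\|z''\|_p>Dt^{1/p-1/r}$, then
$\|z''\|_\infty\le Dt^{-1/r}\le t^{-1/p}\|z''\|_p$. In that case the norming
functional $b\in S_{p'}^n$ of $z''$ satisfies
$$\|b\|_\infty=\big(\|z''\|_\infty/\|z''\|_p\big)^{p-1}\le t^{-1/p'},\qquad
\tr(b^*z)=\|z''\|_p,$$
so that $\|z''\|_p\le\|z\|_{p,t}$. In either case,
$$\|z\|_{p,t}\le\|z\|_p\le\|z\|_{p,t}+(D+D')(2\tau n)^{1/p-1/r}.$$
Choose $\tau$, depending only on $p$, $r$ and $\eta$, so that the last term is
at most $\eta\Lambda'$. Then (\ref{trunc}) gives
$\big|\|Z(x)\|_p-\Lambda'\big|\le4\eta\Lambda'$ on the unit sphere of $S_r^k$.
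This holds whenever
$n\ge\max(\tau^{-1},\delta^{-1}\tau^{-r'/p'})\,k$, and the theorem follows by
taking $\eta$ small. \qed

\medskip

By duality, the case $p=1$ says that for $2<s<\infty$ the space $S_s^k$ is
almost isometric to a quotient of the $C^*$-algebra $M_n$, with $n$
proportional to $k$.

\end{document}
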